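\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\title{Harmonic Polynomials and Schwarz Reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
We show that a harmonic polynomial $p-\overline q$ with $\deg p=n>\deg q=m$ has at most $2m(n-1)+n+C_mn^{6/7}$ zeros, where $C_m$ depends only on $m$. So for every fixed $m$ the number of zeros grows at most linearly in $n$, and the bound $2m(n-1)+n$ conjectured by Lee, Lerario and Lundberg holds up to a term of lower order.

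The proof treats the zeros as fixed points of an $m$-valued reflection and continues a linearising parametrisation from each attracting fixed point up to a critical radius. An elementary example with $(m+1)n-m$ zeros shows that the rate of growth is correct within a factor of two.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
In 1998, A.~Wilmshurst \cite{W}, answering a question of T.~Sheil-Small, showed that a harmonic polynomial
\begin{equation}\label{e:f}
f(z)=p(z)-\overline{q(z)},\qquad \deg p=n>\deg q=m\ge1,
\end{equation}
has at most $n^2$ zeros, and that this is sharp for $m=n-1$. For smaller $m$ he proposed the bound $3n-2+m(m-1)$. D.~Khavinson and G.~\'Swi\k{a}tek \cite{KS} proved it for $m=1$, and L.~Geyer \cite{G} showed that it is attained in this case.

In general the proposed bound is false. S.-Y.~Lee, A.~Lerario and E.~Lundberg \cite{LLL} gave the first counterexamples, more were found in \cite{HLLM}, and Lundberg \cite{Lu} later obtained polynomials with at least $n\sqrt m$ zeros. In \cite{LLL} it was conjectured that the number of zeros is nevertheless linear in $n$ for each fixed $m$, and more precisely at most $2m(n-1)+n$. To our knowledge, no upper bound of smaller order than $n^2$ has been available for any $m\ge2$.

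The obstacle is the following. The zeros of $f$ are the fixed points of the anti-holomorphic relation $\rho=q^{-1}\circ\overline p$. For $m=1$ this is a map, and the argument of \cite{KS} is Fatou's: each attracting fixed point attracts a critical point, and a critical point has only one orbit. For $m\ge2$ there are $m$ choices at every step, so one critical point could serve arbitrarily many fixed points.

In this paper we prove the linear growth for every $m$, with the conjectured leading coefficient $2m+1$. We do not prove the exact inequality of \cite{LLL}: an error term $C_mn^{6/7}$ remains.

Our construction resembles a device from P.~Elbau's work on random normal matrices \cite[Sections 2.2 and 4]{E}. There a polynomial curve is described as the fixed point set of its Schwarz reflection $\rho$. A conformal parametrisation turns $\rho$ into a model map, and this description is continued up to a critical radius, within which $\rho$ is single-valued and $\rho\circ\rho$ is the identity. We do the same at each attracting fixed point of $q^{-1}\circ\overline p$. Now $\rho\circ\rho$ is no longer the identity, but we can require it to stay close to the identity, and we build this requirement into the critical radius. It selects one branch at every step after the first, so Fatou's argument applies. The main work is to show that the requirement is rarely what stops the continuation.

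The first section reduces the problem to counting attracting fixed points and recalls two facts on finitely valent functions. In the second we introduce the critical radius and count the fixed points whose parametrisation reaches a critical point of $p$. In the third we study the deviation of $\rho\circ\rho$ from the identity and count the others. The last section contains the main theorem, a lower bound, and a consequence for the potentials of the normal matrix model.

\section{Harmonic polynomials}
\subsection{The valence}
Throughout, $f$, $p$, $q$, $n$ and $m$ are as in \eqref{e:f}. By \cite{W}, the zeros of $f$ are finite in number.

\begin{definition}
A zero $s$ of $f$ is called a sink if $0<|p'(s)|<|q'(s)|$. We denote by $Z(n,m)$ the largest possible number of distinct zeros of $f$, and by $Z_-(n,m)$ the largest possible number of sinks.
\end{definition}

The following reduction is of a familiar kind (compare \cite{KS,SZ}).

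\begin{proposition}\label{p:reduction}
We have $Z(n,m)\le n+2Z_-(n,m)+m-1$.
\end{proposition}
\begin{proof}
Let $f$ have $N$ zeros. The differential $df$ vanishes at no more than $m-1$ of them. Let $z_0$ be one of the others. We claim that for all small $b\ne0$ in a suitable sector, $f-b$ and $f+b$ together have at least two zeros near $z_0$.

This is clear if $df(z_0)$ is invertible. If it has rank one, we choose real linear coordinates in the target and local coordinates $(u,y)$ at $z_0$ such that $f=(u,\varphi(u,y))$ and $d\varphi(0,0)=0$. Since the zero is isolated, $\varphi(0,\pm y_0)\ne0$ for small $y_0>0$. Let $b=(\alpha,\beta)$ be small and lie in a closed sector which meets the line $\beta=0$ only at the origin. Then the functions
\[ y\mapsto\varphi(\alpha,y)-\beta\quad\text{and}\quad y\mapsto\varphi(-\alpha,y)+\beta \]
have opposite signs at $0$, and equal signs at $y_0$ and at $-y_0$. So one of them vanishes in $(0,y_0)$ and one of them in $(-y_0,0)$, which proves the claim.

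One sector serves for all the zeros. By Sard's theorem we can choose $b$ in it so that $\pm b$ are regular values of $f$ and are not taken at zeros of $p'$. Then one of $f\pm b$ has at least $N-m+1$ zeros. Each of these is either a sink, of index $-1$, or has index $+1$, and the indices add up to $n$.
\end{proof}

\subsection{Finitely valent functions}
We write $\D_r$ for the disc $|t|<r$ and put $\D=\D_1$, with the hyperbolic metric $2|dt|/(1-|t|^2)$. A function is $M$-valent if it takes no value at more than $M$ points. Both parts of the next lemma are classical; for the second see \cite{P}.

\begin{lemma}\label{l:valent}
Let $g$ be holomorphic and $M$-valent on $\D$.
\begin{enumerate}
\item If $g$ has no zeros, then $|g'(t)/g(t)|\le C_0M/(1-|t|)$ with an absolute constant $C_0$.
\item If $g'$ has no zeros, then $g$ is injective on every hyperbolic disc of radius $\kappa$, where $\kappa>0$ depends only on $M$.
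\end{enumerate}
\end{lemma}
\begin{proof}
The image of $\log g$ contains no disc of radius greater than $\pi M$. So the first part follows from Bloch's theorem.

For the second it suffices to bound $(1-|t|)|g''/g'|$, since then $\RE(g'/g'(t))>0$ on a disc around $t$ of radius comparable to $1-|t|$. Suppose there is no bound. After dilations we find functions $g_j$, holomorphic on $\overline\D$, for which this quantity has a maximum $M_j\to\infty$ at a point $t_j$. With $r_j=(1-|t_j|)/M_j$, the functions
\[ G_j(t)=\frac{g_j(t_j+r_jt)-g_j(t_j)}{r_jg_j'(t_j)} \]
satisfy $|G_j''/G_j'|\le2$ for $|t|\le M_j/2$, and $|G_j''(0)|=1$. A subsequence converges to an $M$-valent entire function, that is to a polynomial. Its derivative has no zeros and is not constant, which is impossible.
\end{proof}

\section{The reflection at a sink}
\subsection{The critical radius}
Let $\Sigma$ be the set of zeros of $q'$, and put
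\[ d(z)=\dist(z,\Sigma),\qquad \eps=\frac1{8m}. \]
For $m=1$ the set $\Sigma$ is empty and $d=\infty$.

Let $s$ be a sink and $\lambda=|p'(s)/q'(s)|\in(0,1)$. Near $s$, the equation $q(\rho(z))=\overline{p(z)}$ defines an anti-holomorphic map $\rho$ which fixes $s$. By Koenigs' theorem \cite[Chapter II]{CG} there is a conformal germ $L$ with $L(0)=s$ which conjugates $\rho\circ\rho$ to multiplication by $\lambda^2$. The germ $L^{-1}\circ\rho\circ L$ commutes with this multiplication, so it is a multiple of $\bar t$. After a rotation it equals $\lambda\bar t$, and thus
\begin{equation}\label{e:functional}
q\big(L(\lambda\bar t)\big)=\overline{p(L(t))}.
\end{equation}

\begin{definition}
The critical radius of $s$ is the supremum of all $r$ such that $L$ extends holomorphically to $\D_r$ and satisfies there
\[ p'(L(t))\ne0\quad\text{and}\quad|L(\lambda^2t)-L(t)|<\eps\,d(L(t)). \]
\end{definition}

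\begin{proposition}\label{p:radius}
The critical radius is positive and finite. If $t$ is scaled so that it equals one, then the following holds.
\begin{enumerate}
\item $L'$ has no zeros in $\D$. The map $L$ extends continuously to $\overline\D$, where it omits $\Sigma$ and satisfies \eqref{e:functional} and
\begin{equation}\label{e:close}
|L(\lambda^2t)-L(t)|\le\eps\,d(L(t)).
\end{equation}
\item There is a point $t_0$ with $|t_0|=1$ at which either $p'(L(t_0))=0$ or equality holds in \eqref{e:close}.
\end{enumerate}
\end{proposition}
\begin{proof}
Both conditions of the definition hold near $0$. Equation \eqref{e:functional} persists under continuation. If $M$ is the maximum of $|L|$ on a closed disc around $0$, it gives
\[ \min_{|z|=M}|p(z)|\le\max_{|z|\le M}|q(z)|. \]
As $n>m$, this bounds $M$. By Liouville's theorem the critical radius is finite.

By \eqref{e:functional}, the function $p\circ L$ extends holomorphically to $\D_{1/\lambda}$ as
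\begin{equation}\label{e:h}
h(t)=\overline{q(L(\lambda\bar t))}.
\end{equation}
The cluster set of $L$ at a point of the unit circle is connected and lies in a fibre of $p$. So it is a single point, and $L$ extends continuously. The strict inequality in the definition shows that $L$ omits $\Sigma$ on $\D$. It does so on the circle too, because $L(t)\in\Sigma$ and \eqref{e:close} would give $L(\lambda^2t)\in\Sigma$. Differentiating \eqref{e:functional}, we now see that $L'(t)=0$ implies $L'(\lambda\bar t)=0$. By iteration it would imply $L'(0)=0$, which is false.

Finally, $L=p^{-1}\circ h$ extends holomorphically across every boundary point at which $p'(L)\ne0$. If the second statement failed, both conditions of the definition would therefore hold on a larger disc.
\end{proof}

From now on the critical radius is always one. The dependence of $L$ and $\lambda$ on $s$ is mostly suppressed.

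\begin{definition}
A sink is of the first kind if $p'(L(t_0))=0$ for some $t_0$ with $|t_0|=1$, and of the second kind otherwise.
\end{definition}

\subsection{The curve of the reflection}
Write $p^*(w)=\overline{p(\bar w)}$ and $q^*(w)=\overline{q(\bar w)}$, and consider the curve
\[ Y=\{(z,w)\in\C^2\;|\;p(z)=q^*(w)\}. \]
It has at most $m$ points over each $z$. By \eqref{e:functional}, every sink $s$ gives a map
\[ \Lambda_s:\overline\D\to Y,\qquad \Lambda_s(t)=\big(L(t),\overline{L(\lambda\bar t)}\big). \]

\begin{lemma}\label{l:q}
Let $x\notin\Sigma$. Any two distinct points $\zeta_1,\zeta_2$ of the disc $|\zeta-x|\le\eps\,d(x)$ satisfy
\[ \left|\frac{q(\zeta_1)-q(\zeta_2)}{(\zeta_1-\zeta_2)\,q'(x)}-1\right|\le\frac17. \]
In particular, $q$ is injective on this disc.
\end{lemma}
\begin{proof}
Factorising $q'$, we find $|q'(\zeta)/q'(x)-1|\le(1+\eps)^{m-1}-1<\frac17$ on the disc. It remains to integrate from $\zeta_2$ to $\zeta_1$.
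\end{proof}

\begin{proposition}\label{p:injective}
The map $(s,t)\mapsto\Lambda_s(t)$ is injective. Hence, for each $z\in\C$, there are at most $m$ pairs $(s,t)$ with $t\in\overline\D$ and $L_s(t)=z$.
\end{proposition}
\begin{proof}
Let $x_k=L(\lambda^kt)$ for even $k$ and $x_k=L(\lambda^k\bar t)$ for odd $k$. By \eqref{e:functional} and \eqref{e:close},
\[ q(x_{k+2})=\overline{p(x_{k+1})}\quad\textrm{and}\quad|x_{k+2}-x_k|\le\eps\,d(x_k). \]
By Lemma \ref{l:q}, these conditions determine $x_{k+2}$ from $x_k$ and $x_{k+1}$. So $\Lambda_s(t)=(x_0,\bar x_1)$ determines the whole sequence, and with it the limit $s$. It also determines $t$, because $L$ is injective near $0$.
\end{proof}

We fix the integer $K=\lceil n^{1/7}\rceil\ge2$ and attach to each sink the set
\[ \Omega_s=\{z\in\C\;|\;\overline{p(z)}\in q(L_s(\D))\}=p^{-1}\big(h(\D_{1/\lambda})\big). \]

\begin{definition}
A sink $s$ is heavy if $\Omega_s$ contains at least $K$ zeros of $p'$, counted with multiplicity. Otherwise it is light.
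\end{definition}

\begin{corollary}\label{c:count}
There are at most $m(n-1)$ sinks of the first kind. Each point of $\C$ lies in at most $m^2$ of the sets $\Omega_s$, and there are at most $m^2n/K$ heavy sinks.
\end{corollary}
\begin{proof}
The first statement is Proposition \ref{p:injective} applied to the zeros of $p'$. If $z\in\Omega_s$, then $L_s(\D)$ contains one of the at most $m$ solutions $y$ of $q(y)=\overline{p(z)}$. Each solution is taken by at most $m$ of the maps $L_s$. This gives the second statement, and the third follows because $p'$ has $n-1$ zeros.
\end{proof}

\section{The defect of the reflection}
There remain the light sinks of the second kind. In this section $m\ge2$, and $c$ and $C$ denote positive constants which depend only on $m$ and may change from line to line. We fix a point of $\Sigma$ and translate it to the origin, so that $d(z)\le|z|$. The number $\log|z|$ is called the level of $z$, and also of any point $(z,w)\in Y$.

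\subsection{The jumps}
\begin{definition}
The defect is the function
\[ F(z,w)=\frac{p^*(w)-q(z)}{z\,q'(z)},\qquad(z,w)\in Y,\quad z\notin\Sigma. \]
A jump of a sink $s$ is a point $t\in\overline\D$ with $|F(\Lambda_s(t))|\ge\eps/2$. Its level is that of $L_s(t)$.
\end{definition}

The defect measures the distance of $\rho\circ\rho$ from the identity. Indeed, at the point $\Lambda_s(t)$ we have $p^*(w)=q(L(\lambda^2t))$, so Lemma \ref{l:q} gives
\begin{equation}\label{e:defect}
\frac67\left|\frac{L(\lambda^2t)}{L(t)}-1\right|\le|F(\Lambda_s(t))|\le\frac87\left|\frac{L(\lambda^2t)}{L(t)}-1\right|.
\end{equation}

We first show that a jump takes up room. Pulling back a disc under a map of bounded degree is a standard step in complex dynamics (see e.g.\ \cite{CJY}).

\begin{proposition}\label{p:disc}
Let $t_1$ be a jump of a light sink $s$ and let $J$ be the segment $[\lambda^2t_1,t_1]$. Then the levels of all points of $L(J)$ lie within a distance $B=B(m)$ of the level of the jump. Moreover, there are a point $t_2\in J$ and a disc $\Delta\subset\Omega_s$, with centre $z_0=L(t_2)$ and radius $c|z_0|/K\le|z_0|/2$, such that
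\begin{enumerate}
\item $p$ is $K$-valent on $\Delta$, and
\item there is a holomorphic function $w$ on $\Delta$ with $(z_0,w(z_0))=\Lambda_s(t_2)$ such that, for each $z\in\Delta$, we have $(z,w(z))\in Y$ and $p^*(w(z))=q(x')$ for some $x'$ with $|x'|\le C|z_0|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $x=L(t_1)$ and $r=|t_1|$. The hyperbolic length of $J$ in $\D_{1/\lambda}$ is
\[ \log\frac{(1+\lambda r)(1-\lambda^3r)}{(1-\lambda r)(1+\lambda^3r)}\le\log6. \]
Let $U$ be the set of points of $\D_{1/\lambda}$ within hyperbolic distance one of $J$. By the Schwarz--Pick lemma, $\lambda^2U$ has bounded hyperbolic diameter in $\D$. The function $L$ is $m$-valent and has no zeros. So the first part of Lemma \ref{l:valent} and \eqref{e:close} give
\begin{equation}\label{e:size}
c|x|\le|L(\lambda^2t)|\le C|x|,\qquad t\in U.
\end{equation}
Using \eqref{e:close} once more, we obtain the statement on $L(J)$.

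The function $h$ of \eqref{e:h} is $m^2$-valent on $\D_{1/\lambda}$, and $h'$ has no zeros. By the second part of Lemma \ref{l:valent} and Koebe's theorems, we can cut $J$ into at most $C$ segments $J'$ with the following property. Each $J'$ lies in a domain $G\subset U$ which $h$ maps conformally onto a disc $|\zeta-v|<R$, and $|h-v|\le R/2$ on $J'$. By \eqref{e:defect} we have $|L(\lambda^2t_1)-x|\ge\eps|x|/3$. So for one of these segments the curve $\gamma=L(J')$ has diameter $\ell\ge c|x|$.

Let $W$ be the component of $\{|p-v|<R\}$ which contains $\gamma$. It is bounded and simply connected, and it lies in $\Omega_s$. As $s$ is light, the Riemann--Hurwitz formula shows that $p$ has degree at most $K$ on $W$. Hence
\begin{equation}\label{e:area}
\int_W|p'|^2\,dA\le\pi KR^2.
\end{equation}

Let $\eta$ be the maximum of $\dist(\cdot,\C\setminus W)$ on $\gamma$. We claim that $\eta\ge c\ell/K$, and may assume $\eta<\ell/4$. Choose at least $\ell/(4\eta)$ points of $\gamma$ with mutual distances at least $4\eta$. Every circle around one of them with radius $\varrho\in(\eta,2\eta)$ meets $\gamma$, and it meets the connected unbounded set $\C\setminus W$. So it contains an arc in $W$ along which $\int|p'|\,|dz|\ge R/2$. By the Cauchy--Schwarz inequality,
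\[ \int|p'|^2\,|dz|\ge\frac{R^2}{8\pi\varrho} \]
along this arc. Integrating over $\varrho$ and adding over the points, we get from \eqref{e:area}
\[ \frac\ell{4\eta}\cdot\frac{R^2\log2}{8\pi}\le\pi KR^2, \]
which is the claim.

So $W$ contains a disc $\Delta$ of radius $c|z_0|/K$ around some $z_0=L(t_2)$ with $t_2\in J'$, and the first property holds. For $z\in\Delta$, let $t(z)\in G$ be the solution of $h(t)=p(z)$, and put
\[ w(z)=\overline{L\big(\lambda\,\overline{t(z)}\big)},\qquad x'=L(\lambda^2t(z)). \]
The second property now follows from \eqref{e:functional} and \eqref{e:size}.
\end{proof}

We call $\Delta$ the disc of the jump, and $\log|z_0|$ the level of $\Delta$.

\subsection{The levels of the jumps}
By the size of a subset of $\R$ we mean the least number of unit intervals which cover it. Consider the polynomial
\[ P(z)=q'(z)\prod_{a\in\Sigma}\big(p(z)-\overline{q(a)}\big). \]
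It vanishes at $0$ and has degree at most $mn$. Away from its zeros, $Y$ is an unbranched covering of the $z$-plane and $F$ is holomorphic.

\begin{lemma}\label{l:low}
There are a number $S\le CK^3$ and a set $E_0\subset\R$ of size at most $CK^3\log n$ with the following property. If the disc of a jump of a light sink has level $\tau\notin E_0$, then $P$ has at most $S$ zeros in $|z|\le e^\tau$.
\end{lemma}
\begin{proof}
Let $\Delta$ be such a disc and $r=e^\tau$. It contains at most $CK$ distinct zeros of $P$, so it contains a disc of radius $cr/K^2$ without zeros. Let $\Delta'$ be the concentric disc of half this radius. The linear factors of $q'$ and the factors $p-\overline{q(a)}$ are $K$-valent on $\Delta$. So the first part of Lemma \ref{l:valent} gives
\[ \bigg|\sum_\zeta\frac z{z-\zeta}\bigg|=\bigg|\frac{zP'(z)}{P(z)}\bigg|\le CK^3,\qquad z\in\Delta', \]
where $\zeta$ runs through the zeros of $P$ with multiplicity.

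We average this over $\Delta'$. A term with $|\zeta|\le r/4$ has real part at least $\frac12$. The mean modulus of any other term is at most $CK^2\min\{1,r/|\zeta|\}$. Therefore
\begin{equation}\label{e:inner}
\#\{|\zeta|\le r/4\}\le CK^3+CK^2\sum_{|\zeta|>r/4}\min\{1,r/|\zeta|\}.
\end{equation}
Now introduce the non-decreasing function
\[ \nu(r)=\sum_\zeta\min\{1,r/|\zeta|\}\le mn. \]
The sum in \eqref{e:inner} is at most $2(\nu(r)-\nu(r/8))$. So, with $S=CK^3$ and $C$ large,
\[ \nu(r)\le\tfrac12S\big(1+\nu(r)-\nu(r/8)\big). \]
If $\nu(r)\le S$, then $P$ has at most $S$ zeros in $|z|\le r$. Otherwise
\[ \nu(r)>S\quad\textrm{and}\quad\nu(r/8)\le(1-1/S)\,\nu(r). \]
A sequence of radii with these two properties and with successive ratios at least $8$ has at most $CS\log n$ terms. We take for $E_0$ the logarithms of all such radii.
\end{proof}

\begin{definition}
A gap is a maximal open interval which contains the level of no zero of $P$. It is low if the circles with these levels enclose at most $S$ zeros of $P$.
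\end{definition}

There are at most $S$ low gaps. The points of $Y$ with levels in a given gap form at most $m$ annuli. Each of them covers its image in the $z$-plane $k\le m$ times, so that $\log z$ is a coordinate on it modulo $2\pi ik$.

\begin{lemma}\label{l:core}
There is a constant $T=T(m)$ such that, for each annulus $A$ over a gap, we can find an open subinterval $I_A$ of the gap, possibly empty or unbounded, and a set $E_A$ of size at most $C\log^2n$ with the following properties.
\begin{enumerate}
\item Let the disc of a jump of a light sink have level $\tau$. If the gap contains $[\tau-2,\tau+2]$ and $\Lambda_s(t_2)\in A$, then $\tau\in I_A\cup E_A$.
\item Call the core of $A$ the set of its points whose level lies in $I_A$, at distance at least $T$ from the ends of $I_A$. Any two values of $F$ on the core differ by at most $\eps/5$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta$ be a disc as in the first statement, and let $\tilde\Delta\subset A$ be the graph of the function $w$ from Proposition \ref{p:disc}. For $z\in\Delta$ and $a\in\Sigma$, the moduli $|z|$ and $|a|$ differ by a factor of at least two. So $|z-a|\ge\frac13(|z|+|a|)$, and factorising $q'$ shows that $|q'|\le C|q'(z)|$ on the segment from $z$ to the point $x'$ of that proposition. Hence
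\[ |F|\le C_1\quad\textrm{on }\tilde\Delta,\qquad C_1=C_1(m). \]

Let $u=\log^+(|F|/C_1)$, and let $\mu(\tau)$ be the mean of $u$ over the circle of level $\tau$ in $A$. For every $b\in\C$, the system
\[ p(z)=q^*(w),\qquad p^*(w)=q(z)+bzq'(z) \]
has no solutions at infinity, since its leading forms are multiples of $z^n$ and $w^n$. By B\'ezout's theorem, $F-b$ has at most $n^2$ zeros in $A$, counted with multiplicity. We combine Jensen's formula with the identity
\[ \log^+|\omega|=\frac1{2\pi}\int_0^{2\pi}\log|\omega-e^{i\alpha}|\,d\alpha \]
and find that $\mu$ is convex and that its slope varies by at most $n^2$. With $\bar\mu(\tau)=\frac12(\mu(\tau-2)+\mu(\tau+2))$, this gives
\begin{equation}\label{e:upper}
\bar\mu(\tau)-\mu(\tau)\le n^2.
\end{equation}

At the level $\tau$ of $\Delta$ there is also a lower bound. Let $v$ be the harmonic function on the part of $A$ between the levels $\tau\pm2$ which has the boundary values of $u$. Its mean on the middle circle is $\bar\mu(\tau)$. By Harnack's inequality, $v\ge c\bar\mu(\tau)$ on $\tilde\Delta$, where $u$ vanishes. So the non-negative superharmonic function $v-u$ is at least $c\bar\mu(\tau)$ on a disc of radius $c/K$ in the coordinate $\log z$, centred on the middle circle. Comparison with a logarithm on the concentric unit disc shows that $v-u\ge c\bar\mu(\tau)/\log K$ on the concentric disc of radius $\frac12$. Taking the mean over the middle circle, we obtain
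\begin{equation}\label{e:lower}
\bar\mu(\tau)-\mu(\tau)\ge\frac c{\log K}\,\bar\mu(\tau).
\end{equation}

We put $I_A=\{\mu<1\}$, which is an interval by convexity. Let $E_A$ be the set of all $\tau$ which satisfy \eqref{e:lower} and $\mu(\tau)\ge1$. Then the first statement holds. For $\tau\in E_A$, the inequalities \eqref{e:upper} and \eqref{e:lower} give
\[ 1\le\mu(\tau)\le Cn^2\log K\quad\textrm{and}\quad\mu(\tau\pm2)\ge\Big(1+\frac c{\log K}\Big)\mu(\tau) \]
for at least one of the two signs. Take points of $E_A$ with the same sign and with mutual distances at least two. By convexity, the values of $\mu$ at these points grow geometrically in the direction of that sign. So there are at most $C\log K\log n$ of them, which bounds the size of $E_A$.

At levels in $I_A$ with distance at least one from its ends, the sub-mean value inequality gives $u\le C$, and so $|F|\le C$. By Cauchy's estimates for the Laurent series of $F$ in $z^{1/k}$, the function $F$ differs from its constant term by at most $Ce^{-T/m}$ on the core. The second statement follows for large $T$.
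\end{proof}

\begin{proposition}\label{p:second}
At most $CK^5\log^2n$ light sinks have a point $t_0\in\overline\D$ with
\begin{equation}\label{e:tip}
|L(\lambda^2t_0)-L(t_0)|=\eps|L(t_0)|.
\end{equation}
\end{proposition}
\begin{proof}
Take the union of $E_0$, of the finite ends of the low gaps, and of the sets $E_A$ and the finite ends of $I_A$ for all annuli $A$ over low gaps. Let $E$ be the set of points within distance $B+T+2$ of this union. Its size is at most $CK^3\log^2n$.

Let $t_1$ be a jump of a light sink whose level $\tau_1$ is not in $E$. We show that $\Lambda_s(t_1)$ lies in the core of an annulus over a low gap. The level $\tau$ of the disc of the jump is within $B$ of $\tau_1$, so $\tau\notin E_0$. By Lemma \ref{l:low}, $\tau$ lies in the closure of a low gap, and this gap then contains $[\tau_1-B-2,\tau_1+B+2]$. Hence the path $\Lambda_s(J)$ lies in a single annulus $A$ over it. By Lemma \ref{l:core} we have $\tau\in I_A$. Since $\tau_1$ is further than $B+T$ from the ends of $I_A$, the point $\Lambda_s(t_1)$ lies in the core.

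Next, every light sink with \eqref{e:tip} has a jump with level in $E$. Indeed, \eqref{e:defect} gives $|F(\Lambda_s(t_0))|\ge\frac67\eps$, so $t_0$ is a jump. If its level is not in $E$, then $\Lambda_s(t_0)$ lies in a core. On the whole of this core,
\[ |F|\ge\tfrac67\eps-\tfrac15\eps>\tfrac12\eps. \]
But $F(\Lambda_s(0))=0$. So the path $\Lambda_s([0,t_0])$ passes through the boundary of the core, and there we have a jump with level in $E$.

For each sink in question we choose such a jump. Its disc lies in $\Omega_s$ and has area at least $c/K^2$ with respect to the measure $|z|^{-2}dA$. All these discs lie in the set of points whose level is within $B+1$ of $E$, and this set has measure at most $CK^3\log^2n$. By Corollary \ref{c:count}, no point is covered more than $m^2$ times. The bound follows.
\end{proof}

\section{The valence for fixed $m$}
\subsection{The general result}
\begin{theorem}\label{t:main}
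For every $m\ge1$ there is a constant $C_m$ such that, for all $n>m$,
\begin{align*}
Z_-(n,m)&\le m(n-1)+C_mn^{6/7},\\
Z(n,m)&\le2m(n-1)+n+C_mn^{6/7}.
\end{align*}
In particular, $Z(n,m)$ is at most linear in $n$ for each fixed $m$.
\end{theorem}

\subsection{The case $m=1$}
Here $d=\infty$, so every sink is of the first kind. Corollary \ref{c:count} and Proposition \ref{p:reduction} give $Z_-(n,1)\le n-1$ and $Z(n,1)\le3n-2$. This is the theorem of \cite{KS}, and in this case the argument reduces to theirs.

\subsection{The proof of Theorem \ref{t:main}}
Let $m\ge2$. By Corollary \ref{c:count}, there are at most $m(n-1)$ sinks of the first kind and at most $m^2n^{6/7}$ heavy sinks.

For a light sink of the second kind, Proposition \ref{p:radius} provides a point $t_0$ with equality in \eqref{e:close}. Let $a\in\Sigma$ be a point nearest to $L(t_0)$. After translating $a$ to the origin, the equality becomes \eqref{e:tip}. There are at most $m-1$ choices for $a$, so by Proposition \ref{p:second} the number of these sinks is at most
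\[ CK^5\log^2n\le Cn^{5/7}\log^2n\le Cn^{6/7}. \]
This proves the first inequality. The second follows from Proposition \ref{p:reduction}.\qed

\subsection{Application}
We first complement the theorem by a lower bound. Perturbing $q-\overline q$ by a small polynomial is the device used in \cite{Lu} with random polynomials. The explicit choice below is elementary and may well be known.

\begin{proposition}\label{p:lower}
For all $n>m\ge1$ we have $Z(n,m)\ge(m+1)n-m$.
\end{proposition}
\begin{proof}
Let $q=z^m$ and $p=q+\eta g$, where $g=e^{i\alpha}(z-b)^n$ and $\eta>0$ is small. The zeros of $f$ are the solutions of
\[ \RE g=0,\qquad2\IM z^m+\eta\IM g=0. \]
The first equation describes $n$ lines through $b$, while $\IM z^m=0$ describes $m$ lines through $0$. For generic $\alpha$ and $b$, the two families cross transversally in $mn$ distinct points. Each crossing gives a zero of $f$ nearby.

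Far out on each of the $2n$ rays from $b$, both $\IM g$ and $\IM z^m$ have constant sign. If these signs are opposite, the ray carries one more zero. As we go once round $b$, the first sign alternates from ray to ray, and the second changes at most $2m$ times. So one of the two ways of grouping the rays into $n$ adjacent pairs has at least $n-m$ pairs on which the second sign is constant. Each of these pairs contains a ray with opposite signs.
\end{proof}

\begin{corollary}
For every $m\ge1$,
\[ m+1\le\liminf_{n\to\infty}\frac{Z(n,m)}n\le\limsup_{n\to\infty}\frac{Z(n,m)}n\le2m+1. \]
\end{corollary}

For $m=1$ the upper value is attained \cite{G}. We do not know whether this is so for $m\ge2$.

Finally, we return to the normal matrix model. Let $\Phi$ be a polynomial with $\Phi'=pq'$ and consider the potential
\[ V=|q|^2-2\RE\Phi. \]
For $q(z)=z$ these are, up to scaling, the potentials of \cite{E}, where a small droplet of eigenvalues forms around a minimum.

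\begin{corollary}
The potential $V$ has at most $m(n-1)+C_mn^{6/7}$ local minima with positive definite Hessian.
\end{corollary}
\begin{proof}
We have $\partial_zV=q'(\overline q-p)$ and $\partial_z\partial_{\bar z}V=|q'|^2$. So at such a minimum $q'\ne0$, $p=\overline q$ and $\partial_z^2V=-p'q'$, and positivity of the Hessian means $|p'|<|q'|$. These are non-degenerate zeros of $f$. After a small generic constant is added to $p$, they all become sinks, and Theorem \ref{t:main} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CG} L.~Carleson and T.~W.~Gamelin, \emph{Complex Dynamics}, Springer, New York, 1993.
\bibitem{CJY} L.~Carleson, P.~W.~Jones and J.-C.~Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994), 1--30.
\bibitem{E} P.~Elbau, \emph{Random normal matrices and polynomial curves}, arXiv:0707.0425.
\bibitem{G} L.~Geyer, \emph{Sharp bounds for the valence of certain harmonic polynomials}, Proc. Amer. Math. Soc. 136 (2008), 549--555.
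\bibitem{HLLM} J.~D.~Hauenstein, A.~Lerario, E.~Lundberg and D.~Mehta, \emph{Experiments on the zeros of harmonic polynomials using certified counting}, Exp. Math. 24 (2015), 133--141.
\bibitem{KS} D.~Khavinson and G.~\'Swi\k{a}tek, \emph{On the number of zeros of certain harmonic polynomials}, Proc. Amer. Math. Soc. 131 (2003), 409--414.
\bibitem{LLL} S.-Y.~Lee, A.~Lerario and E.~Lundberg, \emph{Remarks on Wilmshurst's theorem}, Indiana Univ. Math. J. 64 (2015), 1153--1167.
\bibitem{Lu} E.~Lundberg, \emph{The valence of harmonic polynomials viewed through the probabilistic lens}, Proc. Amer. Math. Soc. 151 (2023), 2963--2973.
\bibitem{P} Ch.~Pommerenke, \emph{Linear-invariante Familien analytischer Funktionen I}, Math. Ann. 155 (1964), 108--154.
\bibitem{SZ} O.~S\`ete and J.~Zur, \emph{Number and location of pre-images under harmonic mappings in the plane}, Ann. Fenn. Math. 46 (2021), 225--247.
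\bibitem{W} A.~S.~Wilmshurst, \emph{The valence of harmonic polynomials}, Proc. Amer. Math. Soc. 126 (1998), 2077--2081.
\end{thebibliography}
\end{document}
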